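\documentclass[10pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Zpr}{Z^{\mathrm{pr}}}

\title{On central torsion units and the $Z^*$-Theorem for blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $Z^*$-Theorem suggests that a $p$-block of a finite group should behave as if the centre of its fusion system were central in the group. For odd $p$ and arbitrary defect groups we show that every element of order $p$ in this centre is represented by a central unit of order $p$ in the $p$-adic block algebra. We deduce that the Brauer map is an isomorphism from the modular centre of the block onto that of the corresponding block of the centralizer. In particular the two blocks have the same numbers of ordinary and of modular irreducible characters. The classification of finite simple groups is not used.
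\end{abstract}

\maketitle

\section{Introduction}

How closely do the units of finite order in a group ring reflect the elements of the group? The Zassenhaus Conjecture, the Prime Graph Question and the Isomorphism Problem are all versions of this question, see \cite{MdR}. A productive way to approach them is to pass to a $p$-block and to restrict its lattices to the unit. This is the lattice method of \cite{BM}. It was worked out in \cite{Mar} for Brauer trees which are lines, settling the Prime Graph Question for the Conway groups, and later for all blocks of defect $1$ \cite{CM,EM1} and for some tame blocks \cite{EM2}. Here we study torsion units in blocks with arbitrary defect groups.

Our subject is the central ones. In $\mathbb{Z}G$ they are known by the theorem of Berman and Higman: up to sign they are the elements of $Z(G)$. In a $p$-adic block the problem lies deeper. Call a $p$-element $x$ of a finite group $G$ \emph{isolated} if no other conjugate of $x$ lies in a Sylow $p$-subgroup containing $x$. The $Z^*$-Theorem says that such an element is central modulo $O_{p'}(G)$. It is due to Glauberman for $p=2$ \cite{Gla}, and for odd $p$ it has been derived from the classification of finite simple groups, cf.\ \cite{GR}. Robinson \cite{Rob} found a central unit of order $p$ in the principal block of a minimal counterexample. In this way he tied the theorem to the conjugacy questions on finite $p$-subgroups of units in blocks, for which see \cite{Sco}.

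Being isolated makes sense in every block. Let $k$ be an algebraic closure of $\mathbb{F}_p$ and $\OO$ its ring of Witt vectors. Let $B=\OO Ge$ be a block, $(D,e_D)$ a maximal $B$-Brauer pair and $\FF$ the fusion system of $B$ on $D$. For $Q\le D$ let $e_Q$ be the block of $C_G(Q)$ with $(Q,e_Q)\le (D,e_D)$, and write $e_x=e_{\langle x\rangle}$. The \emph{centre} $Z(\FF)$ is the subgroup of $Z(D)$ formed by the elements which are $\FF$-conjugate only to themselves.\\

\textbf{$Z^*$-Question for blocks:} Let $x\in Z(\FF)$. Is $x$ represented by a central torsion unit of $B$, and do $B$ and $\OO C_G(x)e_x$ have the same invariants?\\

The strongest expectation is that the two blocks are Morita equivalent. For principal blocks this follows from the $Z^*$-Theorem and for nilpotent blocks from Puig's theorem \cite{Pui}. For abelian defect groups Watanabe \cite{Wat} showed that the numbers of characters agree, see also \cite{KK}. For arbitrary defect groups K\"ulshammer and Okuyama \cite{KO} proved that $B$ has at least as many ordinary, and at least as many modular, irreducible characters as the block of the centralizer, cf.\ \cite[Chapter 1]{Sam}.

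For $Z\le Z(\FF)$ the Brauer map gives a homomorphism of $k$-algebras
\[\beta_Z\colon Z(kGe)\longrightarrow Z(kC_G(Z)e_Z),\qquad z\mapsto \Br_Z(z)e_Z .\]

\begin{theorem}\label{ThCentre}
Let $p$ be odd, $B$ a $p$-block of a finite group $G$ with fusion system $\FF$, and $Z\le Z(\FF)$. Then $\beta_Z$ is an isomorphism. Moreover, for $b=\OO C_G(Z)e_Z$ we have
\[|\Irr(B)|=|\Irr(b)|\qquad\text{and}\qquad |\IBr(B)|=|\IBr(b)|.\]
\end{theorem}

The two numerical equalities are also consequences of Alperin's Weight Conjecture, of which we make no use.

Theorem~\ref{ThCentre} rests on the construction of a torsion unit. To state it, let a bar denote reduction modulo $p$, let $\omega_\chi$ be the central character of $\chi\in\Irr(B)$ and put $\beta_x=\beta_{\langle x\rangle}$. Let $\mathbf{D}$ be the decomposition matrix of $B$ and $\mathbf{D}^x$ the matrix of generalized decomposition numbers of $B$ at $(x,e_x)$.

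\begin{theorem}\label{ThUnit}
Let $p$ be odd, $B=\OO Ge$ a block with fusion system $\FF$, and $x\in Z(\FF)$ of order $p$. Then there is a unique $u_x\in Z(B)$ such that
\[u_x^p=e\qquad\text{and}\qquad\beta_x(\bar u_x)=xe_x.\]
It has the following properties.
\begin{itemize}
\item[(i)] Every element in the support of $u_x$ has $p$-part conjugate to $x$, and $B$ is a free $\OO\langle u_x\rangle$-module.
\item[(ii)] With $u_1=e$, the map $x\mapsto u_x$ embeds the group $\Omega_1(Z(\FF))$ in the unit group of $Z(B)$.
\item[(iii)] There is an integer matrix $S$ of determinant $\pm1$ such that
\[\mathbf{D}^x=\operatorname{diag}(\omega_\chi(u_x))\cdot\mathbf{D}\cdot S .\]
In particular the Cartan matrices of $B$ and $\OO C_G(x)e_x$ define equivalent integral quadratic forms.
\end{itemize}
\end{theorem}

We do not obtain a Morita equivalence, and the proof does not cover $p=2$, cf.\ Remark~\ref{RemLimits}.

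Two tools are combined. The first is a form of the lattice method in which Carlson's connectedness theorem \cite{Car} takes over the role of the Brauer tree. It shows that every central unit of order $p$ in a block is supported on a single $p$-section. The second is a congruence modulo $p^2$ which computes most of the obstruction to lifting a unit from $k$ to $\OO$ inside proper centralizers. The rest of the obstruction is removed by the Galois action on class sums and a counting argument.

Section 2 collects the block theory we need and reduces Theorem~\ref{ThCentre} to the vanishing of the projective centre. The two tools are developed in Section 3, and both theorems are proved in Section 4.

\section{Preliminaries and methods}

From now on $p$ is odd. Let $K$ be the field of fractions of $\OO$. It contains all roots of unity of order prime to $p$ and none of order $p$. Characters take their values in an algebraic closure $\bar K$. We use the same letter for an idempotent over $\OO$ and for its reduction. The $p$-part of $g\in G$ is $g_p$, and the \emph{section} of a $p$-element $v$ is the set of all $g$ with $g_p$ conjugate to $v$. For $z$ in $\OO G$ or $kG$ we write $z_Q$ for the part of $z$ supported on $C_G(Q)$. Thus $\Br_Q(z)=z_Q$ for $z\in (kG)^Q$.

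\subsection{Brauer pairs}

The following facts can be found in \cite[Part IV]{AKO}, \cite{Lin} and \cite[Chapter 1]{Sam}.

\begin{itemize}
\item[(B1)] For $c\in kC_G(Q)$ we have $\Br_Q(\Tr_Q^G(c))=\Tr_Q^{N_G(Q)}(c)$. Moreover $\Br_R(\Tr_Q^G(c))=0$ unless $R$ is conjugate to a subgroup of $Q$.
\item[(B2)] Every $B$-Brauer pair is conjugate to a pair $(Q,e_Q)$ with $Q\le D$ fully centralized. Then $e_Q$ has defect group $C_D(Q)$ and fusion system $C_\FF(Q)$, and its Brauer pair at $R\le C_D(Q)$ is $(R,e_{QR})$. In particular $Z(\FF)$ lies in the centre of the fusion system of $e_Q$.
\item[(B3)] If $Y\le Z(G)$ is a $p$-subgroup, then the image of $e$ is a block of $G/Y$ with fusion system $\FF/Y$. The image of $Z(\FF)$ lies in $Z(\FF/Y)$.
\end{itemize}

Let $Y\le Z(G)$ be a $p$-subgroup. The element $\Tr_Y^G(g)$ is $|C_G(g):Y|$ times the class sum of $g$, and if this index is prime to $p$, then $g_p\in Y$. Hence:

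\begin{itemize}
\item[(B4)] The ideal $\Tr_Y^G(kG)$ of $Z(kG)$ is spanned by the class sums of those $g$ for which $Y$ is a Sylow $p$-subgroup of $C_G(g)$. It is a free $kY$-module, and the $p$-regular class sums among these form a basis.
\end{itemize}

The \emph{projective centre} of $B$ is the ideal $\Zpr(B)=\Tr_1^G(kGe)$ of $Z(kGe)$. By (B4) its elements are supported on $p$-regular elements.

\subsection{Sections and decomposition numbers}

To a vector $a=(a_\chi)$ indexed by $\Irr(B)$ we attach the class function
\[\theta_a(g)=\sum_{\chi\in\Irr(B)}a_\chi\chi(g^{-1}).\]
For $w\in B$ put $a(w)=(\chi(w))_\chi$. Then $\theta_{a(w)}(g)=|C_G(g)|\,\varepsilon_g(w)$, where the partial augmentation $\varepsilon_g(w)$ is the sum of the coefficients of $w$ on the class of $g$. In particular, if $w$ is central, then $w$ and $\theta_{a(w)}$ have the same support.

Let $(v,f)$ be a $B$-Brauer element. For $\psi\in\IBr(f)$ let $d^v_\psi=(d^v_{\chi\psi})_\chi$ be the column of generalized decomposition numbers and $\Phi_\psi$ the projective indecomposable character. If $j$ is a primitive idempotent of $\OO C_G(v)f$ belonging to $\psi$, then $d^v_{\chi\psi}=\chi(vj)$. Let $V(v,f)$ be the span of these columns. Brauer's Second Main Theorem and the orthogonality relations \cite[Chapter 5]{Nav} give the following.

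\begin{itemize}
\item[(S1)] The space $\bar K^{\Irr(B)}$ is the direct sum of the $V(v,f)$, taken over the conjugacy classes of $B$-Brauer elements, and $\dim V(v,f)=|\IBr(f)|$. The summands are defined over a cyclotomic field and are pairwise orthogonal for the standard hermitian form. For $a=d^v_\psi$ the function $\theta_a$ vanishes outside the section of $v$, and $\theta_a(vr)=\Phi_\psi(r^{-1})$ for $p$-regular $r\in C_G(v)$.
\item[(S2)] In $Z(\OO G)$ and in $Z(kG)$, multiplication by a block idempotent preserves the span of the class sums of each section. In particular $e$ is supported on $p$-regular elements, and the elements of $Z(kGe)$ with $p$-regular support form a space of dimension $|\IBr(B)|$.
\item[(S3)] For $z\in Z(B)$ let $z[v,f]$ be the part of $z_{\langle v\rangle}f$ supported on the elements with $p$-part $v$. Then $z[v,f]=0$ if and only if the component of $a(z)$ in $V(v,f)$ is zero.
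\end{itemize}

Here (S3) follows from the last formula in (S1), since the elements $\sum_r\Phi_\psi(r^{-1})r$ are linearly independent and each lies in the block of its $\psi$.

For an integer $m$ prime to $p$ let $\sigma_m$ be the linear extension of $g\mapsto g_p^mg_{p'}$. Class multiplication constants are invariant under Galois conjugation of the classes, so $\sigma_m$ is a ring automorphism of $Z(\OO G)$ and of $Z(kG)$. It commutes with the Brauer maps. It fixes all elements with $p$-regular support, in particular the block idempotents and the elements of $\Zpr(B)$.

\subsection{Varieties of modules}

For a finite group $\Gamma$ and a finitely generated $k\Gamma$-module $M$ let $\mathcal{V}(M)$ be the cohomological variety of $M$. We use the following results of Quillen, Avrunin--Scott and Carlson, see \cite[Chapter 5]{Ben}.

\begin{itemize}
\item[(V1)] A subgroup $L\le\Gamma$ of order $p$ determines a line $\ell(L)$ in $\mathcal{V}(k)$, and only conjugate subgroups determine the same line. The restriction of $M$ to $L$ is non-projective if and only if $\ell(L)\subseteq\mathcal{V}(M)$.
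\item[(V2)] If $M$ is projective on a normal subgroup of index $p$, then $\dim\mathcal{V}(M)\le1$. Indeed, the rank variety of $M$ for any elementary abelian subgroup meets a hyperplane only in $0$.
\item[(V3)] If $M$ is indecomposable, then the projective variety of $\mathcal{V}(M)$ is connected \cite{Car}.
\item[(V4)] If $\mathcal{V}(M)\cap\mathcal{V}(N)=\{0\}$, then every homomorphism $M\to N$ factors through a projective module.
\end{itemize}

\subsection{A reduction to the projective centre}

The next lemma is an argument with lower defect groups. Its first part yields the inequalities of K\"ulshammer and Okuyama.

\begin{lemma}\label{LemKernel}
Let $Z\le Z(\FF)$.
\begin{itemize}
\item[(a)] The map $\beta_Z$ is surjective. If it is bijective, then $B$ and $b=\OO C_G(Z)e_Z$ have the same numbers of ordinary and of modular irreducible characters.
\item[(b)] Assume that $\Zpr(B')=0$ for every block $B'$ of a group of order less than $|G|$ whose fusion system has non-trivial centre. Then $\ker\beta_Z\subseteq\Zpr(B)$.
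\end{itemize}
\end{lemma}

\begin{proof}
Let $0\ne z\in Z(kGe)$ and let $(Q,f)$ be a Brauer pair which is maximal with $\Br_Q(z)f\ne0$. Put $N=N_G(Q,f)$. By maximality $\Br_R(\Br_Q(z)f)=0$ for every $p$-subgroup $R$ with $Q<R\le N$. So all $N$-classes in the support of $\Br_Q(z)f$ have defect group $Q$, and
\begin{equation}\label{eqMax}
\Br_Q(z)f\in\Tr_Q^N(kC_G(Q)f).
\end{equation}

(a) Put $C=C_G(Z)$. The $b$-Brauer pairs whose group contains $Z$ are the $B$-Brauer pairs containing $(Z,e_Z)$, and each of them is $C$-conjugate to a subpair of $(D,e_D)$. Since the morphisms of $\FF$ fix $Z$ pointwise, an element of $G$ conjugating one such pair to another lies in $C$.

Let $0\ne y\in Z(kCe_Z)$. Among these pairs choose $(Q,f)$ with $\Br_Q(y)f\ne0$ and $|Q|$ maximal. Then $N_G(Q,f)\le C$. By \eqref{eqMax}, applied in $C$, we have $\Br_Q(y)f=\Tr_Q^{N_G(Q,f)}(c)$ for some $c\in kC_G(Q)f$. Put $z=\Tr_Q^G(c)e$. By (B1), $\Br_Q(z)f=\Br_Q(y)f$, and $\Br_R(z)f'=0$ for every pair $(R,f')$ with $|R|\ge|Q|$ which is not conjugate to $(Q,f)$. Thus $y-\beta_Z(z)$ vanishes at all pairs of larger order, and it is non-zero at fewer pairs of order $|Q|$ than $y$. By induction $y$ lies in the image of $\beta_Z$.

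The dimensions of the two centres are the numbers of ordinary irreducible characters. By (S2) the map $\beta_Z$ respects the decomposition into a $p$-regular and a $p$-singular part. This gives the statement on modular characters.

(b) Let $0\ne z\in\ker\beta_Z$ and choose $(Q,f)$ as at the beginning. We may assume that $Q\le D$ is fully centralized and $f=e_Q$. If $Q=1$, then $z\in\Zpr(B)$ by \eqref{eqMax}. So suppose $Q\ne1$, and put $H=C_G(Q)$ and $Y=Z(Q)$. As $\Tr_Q^N=\Tr_{QH}^N\circ\Tr_Y^H$ on $kH$, we get $\Tr_Y^H(kH)f\ne0$.

If $Z\le Q$, then $\Br_Q(z)f=\Br_Q(\beta_Z(z))f=0$. Hence $Z\not\le Q$. By (B2) and (B3) the image of $f$ is a block of $H/Y$ whose fusion system has non-trivial centre. By assumption $\Tr_Y^H(kH)f$ therefore maps to zero in $k[H/Y]$. By (B4) the kernel of $\Tr_Y^H(kH)\to k[H/Y]$ is $J(kY)\Tr_Y^H(kH)$. It follows that
\[\Tr_Y^H(kH)f= J(kY)\Tr_Y^H(kH)f,\]
contradicting Nakayama's Lemma.
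\end{proof}

\section{Central units of order $p$}

\subsection{The support of a central unit}

As in the work of Hertweck on partial augmentations \cite{Her}, we let $G$ and a unit act on a lattice from opposite sides and use that characters of projective lattices vanish on $p$-singular elements.

\begin{proposition}\label{PropLine}
Let $u\in Z(B)$ with $u^p=e$ and put $U=\operatorname{diag}(\omega_\chi(u))$.
\begin{itemize}
\item[(a)] Let $(v,f)$ be a $B$-Brauer element with $v^p=1$. Then there is $v'\in G$ with $v'^p=1$ such that $\theta_a$ vanishes outside the section of $v'$ for all $a\in U\cdot V(v,f)$.
\item[(b)] If $u\ne e$, then $u$ is supported on the section of one element of order $p$, the block $B$ is free over $\OO\langle u\rangle$, and $\Zpr(B)=0$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $T=\langle t\rangle$ have order $p$ and put $\Gamma=G\times T$. For a primitive idempotent $j$ of $\OO C_G(v)f$ we make $Bj$ an $\OO\Gamma$-lattice by letting $G$ act by left multiplication and $t$ by right multiplication with $vu$. Let $M_j=kGej$ be its reduction. It is projective over $kG$.

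For a second such idempotent $j'$ we have $\operatorname{Hom}_{kG}(M_j,M_{j'})\cong jkGej'$. Since $u$ is central, $T$ acts on this space as $\langle v\rangle$ does by conjugation. The $k\Gamma$-homomorphisms are the fixed points. As $M_j$ is projective over $kG$, those which factor through a projective module are the relative traces from $1$ to $T$. So the stable homomorphisms form the Brauer quotient at $\langle v\rangle$:
\[\underline{\operatorname{Hom}}_{k\Gamma}(M_j,M_{j'})\cong jkC_G(v)j'.\]
For $j=j'$ this is a non-zero local ring. Hence $M_j$ has exactly one non-projective indecomposable summand, and $\mathcal{V}(M_j)$ is a single line by (V2) and (V3). By (V4) the lines of $M_j$ and $M_{j'}$ coincide whenever $jkC_G(v)j'\ne0$. Since $f$ is a block, all $M_j$ have the same line $\ell$.

Let $j$ belong to $\psi$ and put $a=Ud^v_\psi$. The character of $Bj$ at $(g,t)$ is
\[\sum_{\chi\in\Irr(B)}\chi(g)\chi(vuj)=\theta_a(g^{-1}).\]
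Suppose that this is not zero. As $(g,t)$ is $p$-singular, $M_j$ is not projective on the cyclic group $\langle(g_p,t)\rangle$, and hence not on its subgroup of order $p$. That subgroup is therefore not contained in $G$. So $g_p^p=1$ and $\ell=\ell(\langle(g_p,t)\rangle)$. By (V1) this determines the conjugacy class of $g_p$, independently of $\psi$.

(b) Apply (a) to $(v,f)=(1,e)$. Since $a(e)\in V(1,e)$ and $a(u)=Ua(e)$, the unit $u$ is supported on the section of $v'$.

Suppose $v'=1$. Then $a(u)\in V(1,e)$ by (S1). For $\gamma\in\operatorname{Gal}(\bar K/K)$ the characters $\chi$ and $\chi^\gamma$ have the same decomposition numbers. Thus $\chi(u)=\chi^\gamma(u)=\gamma(\chi(u))$. So every $\omega_\chi(u)$ is a $p$-th root of unity in $K$, which forces $u=e$. Hence $v'\ne1$.

Now $\ell\ne\ell(T)$, so all $M_j$ are free over $kT$, and $B$ is free over $\OO\langle u\rangle$. Finally let $\bar z\in\Zpr(B)$. By (S2) it has a lift $z\in Z(B)$ with $p$-regular support. Then $a(uz)\in U\cdot V(1,e)$, so $uz$ is supported on the section of $v'$. But $\bar u\bar z$ lies in the ideal $\Zpr(B)$ and has $p$-regular support. Therefore $\bar u\bar z=0$ and $\bar z=0$.
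\end{proof}

\subsection{The obstruction to lifting}

Let $s\in Z(kG)$ with $s^p=1$ and choose a lift $\tilde s\in Z(\OO G)$. Modulo $p^2$ the power $\tilde s^p$ depends only on $s$. So we can define the Fermat quotient
\[\delta(s)=\overline{(\tilde s^p-1)/p}\in Z(kG).\]
We have $\delta(ss')=\delta(s)+\delta(s')$, and $\delta$ commutes with the $\sigma_m$. It is computed block by block, and we use the same notation in the centre of a block or of a sum of blocks, with the identity of that algebra in place of $1$.

Since $p$ is odd, the logarithm maps $1+p^nZ(\OO G)$ isomorphically onto $p^nZ(\OO G)$ for $n\ge1$. Consequently \emph{$s$ lifts to a central unit of order dividing $p$ if and only if $\delta(s)=0$, and such a lift is unique.}

\begin{lemma}\label{LemCongruence}
Let $Y\le Z(G)$ be a $p$-subgroup and $Q\ge Y$ a $p$-subgroup with $|Q:Y|=p^2$. Then for $s\in Z(kG)$ with $s^p=1$ we have
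\[\Br_Q(\delta(s))=\sum_{Y<R<Q}\Br_Q\big(\delta(\Br_R(s))\big).\]
\end{lemma}

\begin{proof}
Write $\tilde s=\sum_hc_hh$ and fix $g\in C_G(Q)$. The group $Q/Y$ acts by conjugation on the tuples $(h_1,\dots,h_p)$ with product $g$, and it preserves the weight $c_{h_1}\cdots c_{h_p}$. For $Y\le R\le Q$ let $w(R)$ be the total weight of the tuples fixed by $R$. This is the coefficient of $g$ in $(\tilde s_R)^p$. Hence $w(R)=\epsilon+p\,w'(R)$, where $\epsilon=1$ if $g=1$ and $\epsilon=0$ otherwise, and where $w'(R)$ reduces to the coefficient of $g$ in $\delta(\Br_R(s))$.

Let $n\in\{1,p+1\}$ be the number of subgroups strictly between $Y$ and $Q$. The regular orbits contribute a multiple of $p^2$ to $w(Y)$, so
\[w(Y)\equiv\sum_{Y<R<Q}w(R)-(n-1)w(Q)\pmod{p^2}.\]
The terms $\epsilon$ cancel. Dividing by $p$ and using $p\mid n-1$ gives the formula.
\end{proof}

For a block idempotent $f$ of a finite group $C$ we define the group
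\[\mathcal{S}(f)=\{s\in Z(kCf)\mid s^p=f \text{ and } \sigma_m(s)=s^m \text{ for all } m \text{ prime to } p\}.\]
For $y\in Z(kCf)$ with $y^p=0$ put $\exp(y)=f+y+\dots+y^{p-1}/(p-1)!$. Then $\exp(y)^m=\exp(my)$ for all integers $m$, and $\exp(y)$ determines $y$.

\begin{lemma}\label{LemExp}
Let $X\le Z(C)$ be a $p$-subgroup, $I=\Tr_X^C(kCf)$ and
\[W=\{y\in I\mid\sigma_m(y)=my\text{ for all } m \text{ prime to } p\}.\]
For $y\in W$ we have $y^p=0$, $\exp(y)\in\mathcal{S}(f)$ and $\delta(\exp(y))\in I$.
\end{lemma}

\begin{proof}
By (B4) there is a unique expression $y=\sum_ic_iL_i$, where $c_i\in kX$ and the $L_i$ are the $p$-regular class sums in $\Tr_X^C(kC)$. By uniqueness $\sigma_m(c_i)=mc_i$.

We claim that $c_i^p=0$. Let $1\ne h\in X$ have order $q$. The map $g\mapsto g^{1+q}$ permutes the $p$-th roots of $h$ in $X$ in orbits of length $p$, and the coefficients of $c_i$ are constant on these orbits. So $h$ does not occur in $c_i^p$. Moreover $c_i$ has augmentation $0$, because $\sigma_{-1}(c_i)=-c_i$. This proves the claim. It follows that $y^p=0$ and $\exp(y)\in\mathcal{S}(f)$.

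Let $\tilde I$ be the preimage of $I$ in $Z(\OO Cf)$, which is an ideal. Choose lifts $\tilde c_i\in\OO X$ and put $\tilde y=\sum_i\tilde c_iL_if$. Each summand lies in $\tilde I$. Its $p$-th power lies in $p\tilde I$, since $\tilde c_i^p\in p\OO X$. By the multinomial formula $\tilde y^p\in p\tilde I$. Now $\exp(y)$ has a lift $f+\tilde yz$ with $z\in Z(\OO Cf)$, and the $p$-th power of this lift lies in $f+p\tilde I$.
\end{proof}

\section{Proofs of main results}

We first record what follows from the existence of a unit which has the right image at the defect group.

\begin{lemma}\label{LemColumns}
Assume the hypothesis of Lemma~\ref{LemKernel}(b). Let $x\in Z(\FF)$ have order $p$, and let $u\in Z(B)$ satisfy $u^p=e$ and $\Br_D(\bar u)e_D=xe_D$. Then $U=\operatorname{diag}(\omega_\chi(u))$ maps $V(1,e)$ onto $V(x,e_x)$. In particular $a(u)\in V(x,e_x)$.
\end{lemma}

\begin{proof}
We have $u\ne e$, so $\Zpr(B)=0$ by Proposition~\ref{PropLine}(b). By Lemma~\ref{LemKernel} the spaces $V(1,e)$ and $V(x,e_x)$ have the same dimension.

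Reducing $u[x,e_x]$ modulo $p$, applying $\Br_D$ and multiplying by $e_D$ gives $xe_D$, by (S2). So $u[x,e_x]\ne0$. By (S3) the vector $a(u)=Ua(e)$ is not orthogonal to $V(x,e_x)$. Since $U$ is unitary, $U^{-1}V(x,e_x)$ is not orthogonal to $V(1,e)$. By Proposition~\ref{PropLine}(a), applied to $u^{-1}$, the space $U^{-1}V(x,e_x)$ belongs to a single section. By (S1) this must be the section of $1$. Hence $U^{-1}V(x,e_x)\subseteq V(1,e)$, and equality holds by dimension.
\end{proof}

\begin{proposition}\label{PropExistence}
Let $x\in Z(\FF)$ have order $p$. Then there is $u\in Z(B)$ with $u^p=e$ and $\beta_x(\bar u)=xe_x$.
\end{proposition}

\begin{proof}
We use induction on $|G|$. By induction and Proposition~\ref{PropLine}(b), the projective centre vanishes for every block of a smaller group whose fusion system has non-trivial centre. Lemma~\ref{LemKernel} then shows that Theorem~\ref{ThCentre} holds for all smaller groups, and that $\beta=\beta_x$ is surjective with $\ker\beta\subseteq\Zpr(B)$.

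Put $Y=O_p(Z(G))$. If $x\in Y$, take $u=xe$. Otherwise let $X=\langle x\rangle Y$ and $C=C_G(x)=C_G(X)$. Then $X\le Z(\FF)$, $|X:Y|=p$, $e_X=e_x$ and $N_G(X,e_x)=C$.

Suppose first that $D=X$. Then $B$ is nilpotent. Let $i$ be a source idempotent associated with $(D,e_D)$. By \cite{Pui} we have $iBi\cong A\otimes_\OO\OO D$ as interior $D$-algebras, where $A$ is a matrix algebra over $\OO$ with Brauer quotient $A(D)\cong k$. The central element $1\otimes x$ equals $ui$ for a unique $u\in Z(B)$, and $u^p=e$. The image of $x$ in $A$ is a $D$-fixed unit of order dividing $p$, so it maps to $1$ in $A(D)$. Hence $\Br_D(ui)=x\Br_D(i)$. As $kCe_x$ is a matrix algebra over $kD$, this gives $\beta(\bar u)=xe_x$.

From now on $X<D$. Let $I$ and $W$ be as in Lemma~\ref{LemExp}, with $f=e_x$. By (B1), $\Br_R(I)=0$ for every $p$-subgroup $R$ with $X<R\le C$.

\medskip
\textit{Step 1: $\beta$ maps $\mathcal{S}(e)$ bijectively onto $\mathcal{S}(e_x)$.}

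The abelian group $e+J(Z(kGe))$ has $p$-power exponent. So it is the direct product of the subgroup fixed by $\sigma_{-1}$ and the subgroup inverted by $\sigma_{-1}$. The same holds for $e_x+J(Z(kCe_x))$. The map $\beta$ between these groups is surjective, and its kernel lies in $e+\Zpr(B)$, which is fixed pointwise. Therefore $\beta$ is an isomorphism between the inverted subgroups. It commutes with all $\sigma_m$ and with powers, and the assertion follows.

For $y\in W$ let $s_y\in\mathcal{S}(e)$ be the element with $\beta(s_y)=x\exp(y)$, and put
\[\Psi(y)=\beta(\delta(s_y)).\]

\textit{Step 2: $\Psi(y)\in W$ for all $y\in W$.}

Let $(R,f)$ be a $B$-Brauer pair with $Y<R$ and $|R:Y|=p$. We compute $\delta(\Br_R(s_y)f)$. After conjugation $R\le D$ is fully centralized and $f=e_R$. Note that $C_G(R)<G$ by the choice of $Y$.

If $R\ne X$, then $R\langle x\rangle$ properly contains $X$, and so
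\[\Br_{R\langle x\rangle}(s_y)e_{R\langle x\rangle}=\Br_{R\langle x\rangle}(x\exp(y))e_{R\langle x\rangle}=xe_{R\langle x\rangle}.\]
By (B2) the left hand side is the image of $\Br_R(s_y)e_R$ under the map $\beta_x$ of the block $e_R$. That map is injective. So $\Br_R(s_y)e_R$ is the reduction of the unit which the induction hypothesis provides for $e_R$ and $x$, and $\delta(\Br_R(s_y)e_R)=0$. If $R=X$, then by Lemma~\ref{LemExp}
\[\delta(\Br_X(s_y)e_x)=\delta(xe_x)+\delta(\exp(y))=\delta(\exp(y))\in I .\]

Summing over $f$, we find that $\delta(\Br_R(s_y))=0$ unless $R$ is conjugate to $X$, and that
\[\delta(\Br_X(s_y))=\Tr_C^{N_G(X)}\big(\delta(\exp(y))\big)\in\Tr_X^{N_G(X)}(kC).\]
In either case $\delta(\Br_R(s_y))$ is annihilated by $\Br_Q$ for every $p$-subgroup $Q$ containing $R$ with index $p$. Lemma~\ref{LemCongruence}, applied to $s_y+1-e$, now gives $\Br_Q(\delta(s_y))=0$ whenever $Y\le Q$ and $|Q:Y|=p^2$.

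In particular $\Br_Q(\Psi(y))=0$ whenever $X<Q\le C$ and $|Q:X|=p$. So $X$ is a Sylow $p$-subgroup of $C_C(g)$ for every $g$ in the support of $\Psi(y)$, and $\Psi(y)\in I$ by (B4). Finally
\begin{equation}\label{eqWeight}
\sigma_m(\delta(s))=\delta(s^m)=m\,\delta(s)\qquad\text{for all } s\in\mathcal{S}(e).
\end{equation}
Hence $\Psi(y)\in W$.

\medskip
\textit{Step 3: There is $y\in W$ with $\delta(s_y)=0$.}

Since $\sigma_{-1}$ fixes $\ker\beta$ pointwise, \eqref{eqWeight} shows that $\beta(\delta(s))=0$ implies $\delta(s)=0$ for $s\in\mathcal{S}(e)$. So we have to find a zero of $\Psi$.

We first show that $\Psi$ is injective. Let $\Psi(y)=\Psi(y')$. Then $\delta(s_ys_{y'}^{-1})=0$, so $s_ys_{y'}^{-1}$ lifts to $w\in Z(B)$ with $w^p=e$. We have $\beta(\bar w)=\exp(y)\exp(-y')\in e_x+I$, and thus $\Br_D(\bar w)e_D=e_D$. If $w\ne e$, then $w$ has $p$-singular support by Proposition~\ref{PropLine}(b). By (S2) the same would hold for $\Br_D(\bar w)e_D=e_D$, which is false. Hence $w=e$, so $\exp(y)=\exp(y')$ and $y=y'$.

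Let $k_0$ be a finite subfield of $k$ containing the coefficients of $e$ and $e_x$. The group $\operatorname{Gal}(k/k_0)$ acts on $\OO$ and commutes with $\beta$, $\delta$, $\exp$ and the $\sigma_m$, hence with $\Psi$. So $\Psi$ maps the finite set $W\cap k_0C$ injectively into itself. It therefore takes the value $0$.

\medskip
\textit{Step 4: The element $y$ from Step 3 is zero.}

Let $u\in Z(B)$ be the lift of $s_y$ with $u^p=e$. Then $\beta(\bar u)=x\exp(y)$ and $\Br_D(\bar u)e_D=xe_D$. By Lemma~\ref{LemColumns}, $a(u)\in V(x,e_x)$.

Let $v\in X$ with $v\ne x$. The Brauer element $(v,e_v)$ is not conjugate to $(x,e_x)$, so $u[v,e_v]=0$ by (S3). Reducing modulo $p$, applying $\Br_X$ and multiplying by $e_x$, we see by (S2) that no element with $p$-part $v$ occurs in $x\exp(y)$. On the other hand $x\exp(y)\in xe_x+I$, so all elements in its support have their $p$-part in $X$. Thus $\exp(y)$ has $p$-regular support. Then $\exp(y)=\sigma_{-1}(\exp(y))=\exp(-y)$, and $y=0$. Hence $\beta(\bar u)=xe_x$.
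\end{proof}

\textit{Proof of Theorem~\ref{ThCentre}:} By Propositions~\ref{PropExistence} and~\ref{PropLine}(b), the projective centre vanishes for every block whose fusion system has non-trivial centre. For $Z=1$ there is nothing to prove, and for $Z\ne1$ the theorem now follows from Lemma~\ref{LemKernel}. \hfill\qed\\

\textit{Proof of Theorem~\ref{ThUnit}:} The unit exists by Proposition~\ref{PropExistence}. It is unique because $\beta_x$ is injective and $e+pZ(B)$ is torsion-free. It satisfies the assumptions of Lemma~\ref{LemColumns}, so $a(u_x)\in V(x,e_x)$. Together with (S1) and Proposition~\ref{PropLine}(b) this proves (i).

For (ii) let $Z=\Omega_1(Z(\FF))$. Then $\beta_Z(\bar u_x)=xe_Z$ for all $x\in Z$. Since $\beta_Z$ is injective and $e+pZ(B)$ is torsion-free, $u_xu_{x'}=u_{xx'}$. Moreover $u_x\ne e$ for $x\ne1$.

For (iii) put $U=\operatorname{diag}(\omega_\chi(u_x))$. By Lemma~\ref{LemColumns} there is an invertible matrix $S$ over $\bar K$ with $\mathbf{D}^x=U\mathbf{D}S$. As $\mathbf{D}$ has an integral left inverse, the entries of $S$ lie in $\mathbb{Z}[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity. An element $\gamma\in\operatorname{Gal}(\bar K/K)$ sends the row of $U^{-1}\mathbf{D}^x=\mathbf{D}S$ at $\chi$ to the row at $\chi^\gamma$. These two rows are equal, because $\chi$ and $\chi^\gamma$ have the same decomposition numbers. So $S$ is fixed by all $\gamma$ and is an integer matrix.

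If $\mathbf{C}$ is the Cartan matrix of $B$, then by the orthogonality relations the Cartan matrix of $e_x$ is $S^{\mathrm{T}}\mathbf{C}S$. Both determinants are powers of $p$, so $|\det S|$ is a power of $p$. It remains to see that $S^{-1}$ has entries in $\OO$.

Let $i\in B$ be a primitive idempotent belonging to $\varphi\in\IBr(B)$. The column of $U\mathbf{D}=\mathbf{D}^xS^{-1}$ at $\varphi$ is $a(u_xi)$. By (S1), for $p$-regular $r\in C_G(x)$ we have
\[|C_G(xr)|\,\varepsilon_{xr}(u_xi)=\sum_{\psi\in\IBr(e_x)}(S^{-1})_{\psi\varphi}\Phi_\psi(r^{-1}).\]
The $\Phi_\psi$ are dual to the $\psi$, and $C_G(xr)$ is the centralizer of $r$ in $C_G(x)$. Hence
\[(S^{-1})_{\psi\varphi}=\sum_r\varepsilon_{xr}(u_xi)\psi(r)\in\OO,\]
where $r$ runs over representatives of the $p$-regular classes of $C_G(x)$. \hfill\qed

\begin{remark}
Let $x$ be an isolated element of $G$ of odd prime order $p$. A $p$-subgroup of $G$ contains at most one conjugate of $x$. So each block of $G$ has at most one Brauer element of the form $(x,f)$, and this element is central in its fusion system. Theorem~\ref{ThUnit}(iii) then shows, without the classification of finite simple groups, that $\chi(x)$ is a rational integer times a $p$-th root of unity for every $\chi\in\Irr(G)$. By Theorem~\ref{ThCentre} the principal blocks of $kG$ and $kC_G(x)$ have isomorphic centres.
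\end{remark}

\begin{remark}\label{RemLimits}
The assumption that $p$ is odd is used above all in Step 1 of the proof of Proposition~\ref{PropExistence}, where $\sigma_{-1}$ separates the unit from the projective centre. We have no substitute for this when $p=2$. Two further questions are left open: whether the elements of $Z(\FF)$ of order greater than $p$ are also represented by central torsion units of $B$, and whether every central unit of order $p$ in $B$ is one of the $u_x$. Proposition~\ref{PropLine}(b) shows that every such unit shares property (i) of Theorem~\ref{ThUnit} for some element $x$ of order $p$.
\end{remark}

\end{document}
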